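\documentclass{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{RHP}[theorem]{Riemann-Hilbert Problem}
\newtheorem{DBAR}[theorem]{$\overline{\partial}$-Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\sig}{\sigma_3}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
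\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[DNLS and focusing NLS without decay]{Global Well-Posedness for the Derivative and Focusing Cubic Nonlinear Schr\"odinger Equations without Decay at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the derivative and the focusing cubic nonlinear Schr\"odinger equations on the line, with no assumption of decay, periodicity or smallness. We prove that both equations have global solutions, depending continuously on the data, for all data in the uniformly local Sobolev space $H^2_{\ul}(\R)$. For smooth data with bounded derivatives the amplitude is $O(t^{1+\eps})$, and the exponent $1$ is optimal. Generic smooth limit-periodic data give unbounded solutions. Global existence persists for data growing at any power below the self-similar one, at which solutions can blow up. The proof replaces the scattering data by a $\dbar$-interpolation of truncated Jost solutions, and the conservation laws by a maximum principle in the spectral variable.
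\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper establishes global well-posedness for the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{DNLS}
iu_t+u_{xx}+i(|u|^2u)_x=0
\end{equation}
and for the focusing cubic equation (NLS)
\begin{equation}\label{NLS}
iu_t+u_{xx}+2|u|^2u=0,
\end{equation}
for every initial datum $u(x,0)=u_0(x)$ in $H^2_{\ul}(\R)$. Here $H^k_{\ul}(\R)$ is the space with norm
\[
\|f\|_{H^k_{\ul}}=\sup_{y\in\R}\|f\|_{H^k(y,y+1)} .
\]
Nothing is assumed about the form of $u_0$ at infinity or about the spectrum of its Lax operator. The other sign in \eqref{DNLS} is obtained by reflecting $x$.

For data that vanish at infinity the theory is well developed. Equation \eqref{DNLS} is $L^2$-critical, and mass, momentum and energy control the $H^1$ norm when the mass is below $4\pi$ \cite{Wu15}. Jenkins, Liu, Perry and Sulem used inverse scattering to prove soliton resolution for generic large data in the weighted space $H^{2,2}(\R)$ \cite{JLPS18}, and then global existence for all such data \cite{JLPS20}. Bahouri and Perelman removed the weights \cite{BP22}, and $L^2(\R)$ was reached in \cite{HKNV}. Large periodic data were treated only recently \cite{BP26}. In all these results the mass, on the line or on one period, is finite.

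When the mass is infinite and there is no period, the question is whether mass arriving from far away can collapse. Inverse scattering handles localized perturbations of special backgrounds such as plane waves; see \cite{BM19}. For the cubic equation, general bounded data are discussed by Dodson, Soffer and Spencer \cite{DSS20}, and almost periodic data by Oh \cite{Oh15}. Klaus \cite{Klaus26} has recently proved global well-posedness for the \emph{defocusing} sign in the modulation space $M^{\infty,1}$. For KdV, Kotani \cite{Kotani23} constructed the flow for general smooth bounded data. In these last two cases the Lax operator is self-adjoint. For \eqref{DNLS} and \eqref{NLS} it is not, and plane waves can be modulationally unstable. As far as we know, global existence was open for both equations even when $u_0$ is a general sum of two plane waves with incommensurate frequencies.

\subsection{The Lax Representation}

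We treat the two equations together. Put
\[
p=2\ \text{ for \eqref{DNLS}},\qquad p=1\ \text{ for \eqref{NLS}},\qquad \lam=z^p .
\]
By \cite{KN78,ZS72}, a smooth function $u$ is a solution if and only if $U_t-V_x+[U,V]=0$, where
\begin{equation}\label{Lax}
\begin{aligned}
U&=-i\lam\sig+z^{p-1}Q,\qquad
\sig=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\\
V&=2\lam U-iz^{2p-2}Q^2\sig+iz^{p-1}\sig Q_x+(p-1)zQ^3 .
\end{aligned}
\end{equation}
A smooth solution therefore has a fundamental matrix $\Phi(x,t,z)$, entire in $z$, with
\begin{equation}\label{LS}
\Phi_x=U\Phi,\qquad \Phi_t=V\Phi,
\end{equation}
and $\Phi(0,0,z)=I$. If $p=2$, then $\Phi(x,t,0)=I$.

For a scalar or matrix function of $z$ write $F^\#(z)=F(\bar z)^*$. Let $\calG$ be the group of $2\times2$ matrix functions with
\[
\det F=1,\qquad F^\#=F^{-1}.
\]
Such a function is unitary for real $z$, and $F_{11}=F_{22}^\#$, $F_{21}=-F_{12}^\#$. Its operator norm satisfies $|F(z)|=|F(z)^{-1}|=|F(\bar z)|$. Since $U$ and $V$ are traceless, and skew-Hermitian for real $z$, we have $\Phi\in\calG$. This symmetry takes the place of a coercive conservation law.

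\subsection{Global Solutions and Their Growth}

Every statement below holds for both \eqref{DNLS} and \eqref{NLS}. We write $\jb{x}=(1+x^2)^{1/2}$, and $C_b^\infty$ for the Fr\'echet space of smooth functions on $\R$ that are bounded together with all their derivatives.

\begin{theorem}\label{thm:main}
For every $u_0\in H^2_{\ul}(\R)$ there is a continuous function $u=\calM u_0$ on $\R^2$ that solves the equation in the sense of distributions and has initial value $u_0$. The map $\calM$ has the following properties, for each $k\ge2$ and $0\le j\le k-2$.
\begin{enumerate}
\item[(i)] If $u_0\in H^k_{\ul}$, then $\partial_x^ju$ is continuous and
\[
\|\partial_x^ju(\cdot,t)\|_{L^\infty}\le C\jb{t}^{(1+pj)\left(1+\frac{10}{k-1}\right)},\qquad t\in\R,
\]
where $C$ depends only on $k$ and, polynomially, on $\|u_0\|_{H^k_{\ul}}$.
\item[(ii)] If $u_0^n$ is bounded in $H^k_{\ul}$ and converges to $u_0$ locally uniformly, then $\partial_x^j\calM u_0^n\to\partial_x^j\calM u_0$ locally uniformly on $\R^2$. The map $\calM$ is the only extension of the classical solution map on $H^\infty(\R)$ with this property.
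\item[(iii)] If $u_0\in H^3_{\ul}$, then on any compact time interval containing $0$, $u$ is the only solution in $L^\infty_tW^{1,\infty}_x$ with initial value $u_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
A loss of derivatives is already present in the linear equation. The datum $e^{-ix^2/4}\jb{x}^{-1}$ lies in $H^1_{\ul}$, and its free evolution is unbounded at $t=1$; see \cite{BS10}. For $k=2$ we claim uniqueness only in the sense of (ii).
\end{remark}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(i)] The equation defines a global flow on $C_b^\infty$, and each solution satisfies $\|u(\cdot,t)\|_{L^\infty}\le C_\eps\jb{t}^{1+\eps}$ for every $\eps>0$.
\item[(ii)] If $u_0\in H^2_{\ul}$ is almost periodic, then so is $u(\cdot,t)$, and its frequency module is contained in that of $u_0$.
\item[(iii)] If $u_0,v_0\in H^3_{\ul}$ and $u_0-v_0\in L^2$, then $u(\cdot,t)-v(\cdot,t)\in L^2$ for all $t$.
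\end{enumerate}
\end{corollary}

Deift conjectured that solutions of KdV with almost periodic data are almost periodic in time \cite{Deift08}. A counterexample of low regularity was given in \cite{CKV24}. For our equations, even boundedness fails for generic smooth limit-periodic data. Let $\mathcal P$ be the closure in $C_b^\infty$ of the functions that have an integer period.

\begin{theorem}\label{thm:growth}
\begin{enumerate}
\item[(i)] There is $u_0\in C_b^\infty$ for which
\[
\limsup_{t\to\infty}\frac{\log t}{t}\,\|u(\cdot,t)\|_{L^\infty}>0 .
\]
\item[(ii)] For $u_0$ in a dense $G_\delta$ subset of $\mathcal P$, $\limsup_{t\to\infty}\|u(\cdot,t)\|_{L^\infty}=\infty$.
\end{enumerate}
\end{theorem}

The data need not be bounded. For $\sigma\ge0$, let $\calB^\sigma$ be the Fr\'echet space of smooth functions with
\[
|\partial_x^jf(x)|\le C_j\jb{x}^{\sigma(j+1/p)},\qquad j\ge0 .
\]
In terms of the scaling of the equation, these are the functions whose frequency near $x$ is at most $\jb{x}^\sigma$. Thus $\calB^0=C_b^\infty$.

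\begin{theorem}\label{thm:unbounded}
Let $0\le\sigma<1$ and $u_0\in\calB^\sigma$.
\begin{enumerate}
\item[(i)] There is a smooth solution $u$ on $\R^2$ with initial value $u_0$. On compact time intervals it is bounded in $\calB^{\sigma'}$, where $\sigma'=15\sigma/(1-\sigma)$.
\item[(ii)] A smooth solution with initial value $u_0$ that is bounded in some $\calB^\tau$, $\tau<1$, on a time interval containing $0$ coincides with $u$ there.
\end{enumerate}
In particular, the equation defines a global flow on $\bigcap_{\sigma>0}\calB^\sigma$. On the other hand, there is a smooth solution in $\calB^1$ that blows up at $x=0$ in finite time.
\end{theorem}

Consider a smooth stationary random field whose derivatives of all orders have finite moments of all orders. By the Sobolev inequality and the Borel--Cantelli lemma, it lies almost surely in $\bigcap_{\sigma>0}\calB^\sigma$. So Theorem \ref{thm:unbounded} provides the dynamics on the whole line for the random fields of integrable turbulence \cite{Zakharov09}.

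\medskip
The rest of the paper is arranged as follows. The task is to bound $u(0,t)$, for $|t|\le T$, by local norms of $u_0$. Waves with spectral parameter $\lam$ travel at speed at most about $4|\lam|$. In Section \ref{sec:reduction} we therefore build Jost solutions at $\lam$ from the data on $|x|\lesssim T|\lam|$ alone, and patch them together. The result is not analytic, but its $\dbar$-derivative is small outside a disk. Non-analytic extensions of scattering data go back to \cite{MM08,DM08} and were applied to DNLS in \cite{JLPS18}.

In Section \ref{sec:decomp} we solve away the $\dbar$-derivative. This leaves a Riemann-Hilbert problem on a circle, with $\Phi$ as its interior solution. The use of an entire solution inside a large disk is due to Zhou \cite{Zhou89b}; see also \cite{BM19,JLPS20}. The jump on the circle is exponentially large in $T$. Proposition \ref{prop:max} nevertheless gives polynomial bounds, by a maximum principle for the logarithm of the norm. It is a quantitative counterpart of Zhou's vanishing lemma \cite{Zhou89a}, which was used for DNLS in \cite{JLPS20}. Subharmonic functions play a related role in Donaldson's approach to loop group factorization \cite{Donaldson92}.

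Theorems \ref{thm:main} and \ref{thm:unbounded} are proved in Section \ref{sec:global}. Theorem \ref{thm:growth} is proved in Section \ref{sec:growth} by making many solitons collide in phase, a well-known source of large amplitudes \cite{SP16}. The Darboux transformation that we need is recalled in Appendix \ref{app:Darboux}.

\section{Reduction to a $\dbar$-Problem}\label{sec:reduction}

\subsection{Conjugation}

We begin with the classical diagonalization of the Lax pair at $z=\infty$; compare \cite{DS85}. Give $\partial_x^ju$ and $\partial_x^j\bar u$ the weight $1+pj$, and let $\partial_t$ act on differential polynomials through the equation.

\begin{lemma}\label{lem:formal}
There is a unique formal series $S=\sum_{n\ge1}S_nz^{-n}$ with off-diagonal coefficients such that $e^{-S}Ue^S-e^{-S}(e^S)_x$ is diagonal. It has the following properties.
\begin{enumerate}
\item[(i)] $S_n$ is a skew-Hermitian differential polynomial of weight $n$. If $p=2$, then $S$ is odd in $z$.
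\item[(ii)] We have
\begin{align*}
e^{-S}Ue^S-e^{-S}(e^S)_x&=-i\Big(\lam+\sum_{n\ge0}\alpha_n\lam^{-n}\Big)\sig,\\
e^{-S}Ve^S-e^{-S}(e^S)_t&=-i\Big(2\lam^2+\sum_{n\ge0}\beta_n\lam^{-n}\Big)\sig,
\end{align*}
where $\alpha_n,\beta_n$ are real differential polynomials of weights $p(n+1)$ and $p(n+2)$, and $\partial_t\alpha_n=\partial_x\beta_n$. If $p=1$, then $\alpha_0=\beta_0=0$.
\item[(iii)] Write $\calR=e^S\sig e^{-S}=\sig+\sum_{n\ge1}\calR_nz^{-n}$. Then $|(\calR_1)_{12}|=|u|$. Moreover, $\partial_x^ju$ is a universal polynomial of weight $1+pj$ in the entries of $\calR_1,\dots,\calR_{1+pj}$, where $\calR_n$ has weight $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient of $z^{p-n}$ in $e^{-S}Ue^S-e^{-S}(e^S)_x$ is $-2i\sig S_n$ plus a real Lie polynomial in $i\sig$, $Q$, and the $S_m$, $\partial_xS_m$ with $m<n$. The vanishing of its off-diagonal part determines $S_n$, and all coefficients lie in $\mathfrak{su}(2)$. If $p=2$, then $U(-z)=\sig U(z)\sig$, and likewise for $V$. By uniqueness $S$ is then odd, and the diagonal parts of the transformed matrices are even.

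The transformed pair still has zero curvature. Hence the leading coefficient of the off-diagonal part of the transformed $V$ commutes with $\sig$, so this part vanishes. The diagonal part of the zero curvature equation gives $\partial_t\alpha_n=\partial_x\beta_n$. It also shows that the coefficient of $\lam^1$ in the transformed $V$ has zero $x$-derivative. This coefficient is a differential polynomial of positive weight, so it is zero. If $p=1$, then $\alpha_0=0$ by inspection, and $\beta_0=0$ for the same reason.

The terms linear in $u$ satisfy $2i\sig S_1=Q$ and $2i\sig S_{n+p}=-\partial_xS_n$. So $(S_{1+pj})_{12}$ equals $(-1)^j(2i)^{-j-1}\partial_x^ju$ plus a polynomial in lower derivatives. Since $S=\frac12\log(\calR\sig)$, (iii) follows by induction.
\end{proof}

Fix $k\ge2$ and truncate:
\[
G=\exp\sum_{n=1}^{pk}S_nz^{-n}\in\calG,\qquad
a=\lam+\sum_{n=0}^{k-1}\alpha_n\lam^{-n},\qquad
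b=2\lam^2+\sum_{n=0}^{k-1}\beta_n\lam^{-n}.
\]
For a solution $u$, the form $a\,dx+b\,dt$ is closed. Define $r$ and $\tilde r$ by
\begin{equation}\label{conj}
G^{-1}UG-G^{-1}G_x=-ia\sig+r,\qquad G^{-1}VG-G^{-1}G_t=-ib\sig+\tilde r .
\end{equation}
The Laurent series of $r$ and $\tilde r$ converge for $z\ne0$ and contain only terms of weight at least $1+pk$. The functions $G$ and $a$ involve derivatives of order less than $k$, and $r$ is affine in $\partial_x^ku,\partial_x^k\bar u$.

Suppose that $|\partial_x^ju|\le\Lambda^{1+pj}$ for $j<k$, and that $|z|\ge C_k\Lambda$. By homogeneity and the inequality $|\imag\lam^{-n}|\le n|\lam|^{-n-1}|\imag\lam|$,
\begin{equation}\label{r.est}
\begin{gathered}
|r|+|\lam\partial_\lam r|\lesssim|z|^{p-1-pk}\big(\Lambda^{1+pk}+|\partial_x^ku|\big),\\
|\partial_\lam a-1|\lesssim(\Lambda/|z|)^{2p},\qquad \frac{\imag a}{\imag\lam}\ge\frac12 .
\end{gathered}
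\end{equation}
If the bound on $\partial_x^ju$ holds for $j\le k+1$, then also
\begin{equation}\label{rt.est}
|\tilde r|\lesssim|z|^{2p}(\Lambda/|z|)^{1+pk},\qquad|\imag b|\le5|\lam||\imag\lam| .
\end{equation}

\subsection{$\dbar$-interpolation of truncated Jost solutions}

Until the end of Section \ref{sec:decomp}, fix $A,T\ge1$, and fix $k\ge2$ and $\sigma\in[0,1)$ such that
\[
\kappa:=(1-\sigma)(1+pk)-2p\ge1 .
\]
Bounded data correspond to $\sigma=0$. Unless stated otherwise, implied constants depend only on $k$ and $\sigma$. Put
\[
L_\rho=100\,T\rho^p,\qquad\Lambda_\rho=A\rho^\sigma,\qquad\Gamma=TA^{1+pk},\qquad
\delta_\rho=T\rho^{2p}(\Lambda_\rho/\rho)^{1+pk}=\Gamma\rho^{-\kappa}.
\]

\begin{definition}\label{def:regular}
A \emph{regular solution} is a smooth solution on a time interval $I$, with $0\in I\subset[-T,T]$, which is bounded in $\calB^\sigma$ and whose initial value satisfies, for every $\rho\ge1$,
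\begin{equation}\label{H}
\sup_{|x|\le L_\rho}|\partial_x^ju_0|\le\Lambda_\rho^{1+pj}\quad(j<k),\qquad
\frac1{L_\rho}\int_{-L_\rho}^{L_\rho}|\partial_x^ku_0|^2\,dx\le\Lambda_\rho^{2(1+pk)} .
\end{equation}
An integer $n\ge1$ is \emph{allowed} if $n<\kappa$, or if $n=\kappa$ and $\sigma=0$.
\end{definition}

The bound in $\calB^\sigma$ will be used only qualitatively. Set
\begin{equation}\label{R}
R=C_1\Gamma^{2/\kappa},
\end{equation}
and let $\rho$ run over $R,2R,4R,\dots$. Since $\delta_R=C_1^{-\kappa}\Gamma^{-1}$ and $T\le\Gamma$, the sum
\begin{equation}\label{small}
\sum_\rho\delta_\rho\log(2T\rho)
\end{equation}
is as small as we wish once $C_1=C_1(k,\sigma)$ is large. Then $\Lambda_\rho/\rho$ is small too.

Write $\eta=|\imag\lam|$ and $\Sigma=\{z:\imag\lam=0\}$. If $\phi_x=(-ia\sig+r)\phi$, then $m=\phi_1/\phi_2$ satisfies
\begin{equation}\label{Riccati}
m_x=-2iam+r_{12}+(r_{11}-r_{22})m-r_{21}m^2 .
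\end{equation}
For $\rho/2\le|z|\le2\rho$ and $\pm\imag\lam>0$, let $m_\rho(x,z)$ be the solution of \eqref{Riccati} at time $0$, for $x$ between $0$ and $\pm L_\rho$, with $m_\rho(\pm L_\rho,z)=0$. Put $\mu_\rho(z)=m_\rho(0,z)$.

\begin{lemma}\label{lem:Jost}
The function $m_\rho$ exists, is analytic in $z\notin\Sigma$, and has the following properties.
\begin{enumerate}
\item[(i)] $|m_\rho|\lesssim\delta_\rho$.
\item[(ii)] $|\mu_{2\rho}-\mu_\rho|\lesssim e^{-L_\rho\eta}\,|m_{2\rho}(\pm L_\rho,z)|$ for $\rho\le|z|\le2\rho$.
\item[(iii)] For fixed $x$ and $\imag\lam$,
\[
\rho^{-p}\int|m_\rho|\,d\real\lam\lesssim\delta_\rho':=\delta_\rho\big(\delta_\rho+T^{1/2}\Lambda_\rho^{2p}\rho^{-p}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\imag\lam>0$; the other case is the same. Let
\[
h(y)=\rho^{p-1-pk}\big(\Lambda_\rho^{1+pk}+|\partial_x^ku_0(y)|\big).
\]
By \eqref{H}, on $[0,L_\rho]$ we have $\|h\|_{L^2}\lesssim\delta_\rho L_\rho^{-1/2}$ and $\|h\|_{L^1}\lesssim\delta_\rho$. By \eqref{r.est}, $|r|\lesssim h$. The integral form of \eqref{Riccati} is
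\begin{equation}\label{Volterra}
m(x)=-\int_x^{L_\rho}e^{2i\int_x^ya}\big(r_{12}+(r_{11}-r_{22})m-r_{21}m^2\big)(y)\,dy ,
\end{equation}
and the exponential has modulus at most $e^{-\eta(y-x)}$. A contraction argument gives existence, analyticity and (i). The difference $m_{2\rho}-m_\rho$ solves a homogeneous linear equation with coefficient $-2ia+O(h)$, which gives (ii).

For (iii), write $\lam=\xi+i\eta$. In each component of $\C\setminus\Sigma$, the variable $\xi$ ranges over at most two intervals of length $O(\rho^p)$. By \eqref{Volterra} and \eqref{r.est},
\[
m_\rho=\int_x^{L_\rho}e^{2i\xi(y-x)}f(y,\xi)\,dy+O(\delta_\rho^2),
\]
where $|f|\lesssim h$ and
\[
|\partial_\xi f|\lesssim\big(\rho^{-p}+L_\rho\Lambda_\rho^{2p}\rho^{-2p}\big)h\lesssim T\Lambda_\rho^{2p}\rho^{-p}h .
\]
Write $f(y,\xi)=f(y,\xi_0)+\int_{\xi_0}^\xi\partial_\xi f$. By Minkowski's inequality and Plancherel's theorem, the $y$-integral has $L^2(d\xi)$ norm $O(T\Lambda_\rho^{2p}\delta_\rho L_\rho^{-1/2})$. The Cauchy--Schwarz inequality gives (iii).
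\end{proof}

Let $\varphi\ge0$ be smooth and supported in $[1/2,2]$, with $\sum_{l\in\mathbb Z}\varphi(2^ls)=1$ for $s>0$. Let $\chi$ be smooth, zero on $[0,1]$ and one on $[2,\infty)$. For $|z|\ge R$ define
\[
\mu=\sum_\rho\varphi(|z|/\rho)\,\chi(L_\rho\eta)\,\mu_\rho,\qquad
P=(1+\mu\mu^\#)^{-1/2}\begin{pmatrix}1&\mu\\-\mu^\#&1\end{pmatrix}.
\]
These functions are smooth. Define $P_\rho$ in the same way from $\mu_\rho$. For $|t|\le T$, put $\theta=2\lam^2t$ and
\begin{equation}\label{Psi}
\Psi(z)=G(0,0,z)P(z)e^{i\theta\sig},\qquad
W=\Psi^{-1}\dbar\Psi=e^{-i\theta\sig}P^{-1}(\dbar P)e^{i\theta\sig}.
\end{equation}
Extend $W$ by zero to $|z|<R$. Since $\Psi\in\calG$, the matrix $W$ is traceless and $W^\#=-W$. Both $\Psi$ and $W$ depend on the solution only through $u_0$.

\begin{lemma}\label{lem:W}
For $\rho\le|z|<2\rho$,
\begin{equation}\label{W.point}
|\mu-\mu_\rho|\lesssim\delta_\rho e^{-L_\rho\eta},\qquad
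|W|\le W_*:=C\delta_\rho L_\rho\rho^{p-1}e^{-L_\rho\eta/2}.
\end{equation}
With $W_*=0$ for $|z|<R$, and $d^2w$ denoting area measure, the following hold.
\begin{enumerate}
\item[(i)] The function $\frac1\pi\int W_*(w)|z-w|^{-1}d^2w$ is at most $1/2$ and tends to $0$ as $z\to\infty$.
\item[(ii)] If $n$ is allowed, then $\int|w|^{n-1}|W|\,d^2w\lesssim R^n$. The integral converges uniformly over $|t|\le T$ and over data satisfying \eqref{H}.
\end{enumerate}
\end{lemma}

\begin{proof}
On this shell only the terms $\rho$ and $2\rho$ occur in $\mu$. Where $L_\rho\eta\le2$, the cutoffs have derivatives $O(L_\rho\rho^{p-1})$. Where $L_\rho\eta\ge2$, we have $\mu=\mu_\rho+\varphi(|z|/2\rho)(\mu_{2\rho}-\mu_\rho)$. Lemma \ref{lem:Jost} thus gives the first bound in \eqref{W.point}, and
\[
|\dbar\mu|\lesssim L_\rho\rho^{p-1}e^{-L_\rho\eta}\,\omega,\qquad
\omega=|\mu_\rho|+|\mu_{2\rho}|+|m_{2\rho}(\pm L_\rho,\cdot)| .
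\]
Since $2|\imag\theta|\le8T|\lam|\eta\le L_\rho\eta/2$,
\begin{equation}\label{W.omega}
|W(z)|\lesssim L_\rho\rho^{p-1}e^{-L_\rho\eta/2}\big(\omega(z)+\omega(\bar z)\big).
\end{equation}
This gives the second bound in \eqref{W.point}.

On the shell, $\eta$ is comparable to $\rho^{p-1}\dist(w,\Sigma)$. So $W_*\lesssim\delta_\rho s^{-1}e^{-c\dist(w,\Sigma)/s}$, where $s=(L_\rho\rho^{p-1})^{-1}$. Integrating first parallel to the rays of $\Sigma$, we find that the shell contributes $O(\delta_\rho\log(\rho/s))=O(\delta_\rho\log(2T\rho))$ to the integral in (i). Each contribution tends to $0$ as $z\to\infty$, and \eqref{small} is small. This proves (i).

On the shell, $d^2w$ is comparable to $\rho^{2-2p}\,d\real\lam\,d\imag\lam$. By \eqref{W.omega} and Lemma \ref{lem:Jost}, the shell contributes $O(\rho^n\min(\delta_\rho,\delta'_\rho))$ to the integral in (ii). If $n<\kappa$, then $\sum\rho^n\delta_\rho\lesssim R^n$. If $n=\kappa$ and $\sigma=0$, then
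\[
\sum_\rho\rho^\kappa\delta'_\rho=\Gamma\sum_\rho\big(\delta_\rho+T^{1/2}A^{2p}\rho^{-p}\big)\lesssim\Gamma^2\le R^\kappa .\qedhere
\]
\end{proof}

\subsection{Behavior at infinity}

For a regular solution and $t\in I$, define
\[
N(z)=\Phi(0,t,z)\Psi(z),\qquad|z|\ge R .
\]
Then $N\in\calG$ and $\dbar N=NW$. Let $\gamma$ be the ray $\arg z=\pi/(2p)$, on which $\lam$ is purely imaginary.

\begin{lemma}\label{lem:infinity}
The function $N$ is bounded, and $N\to I$ at infinity if $p=1$. As $z\to\infty$ along $\gamma$,
\begin{equation}\label{recon}
N\sig N^{-1}=G(0,t,z)\,\sig\,G(0,t,z)^{-1}+O(|z|^{-\kappa-2p}).
\end{equation}
\end{lemma}

\begin{proof}
In this proof constants may depend on the solution and on $A,T$. Let $\rho$ be large, $\rho\le|z|\le2\rho$ and $\pm\imag\lam>0$. The bounds \eqref{r.est} and \eqref{rt.est} hold on $[-L_\rho,L_\rho]\times I$ with $\Lambda=C\rho^\sigma$. Hence, on this set,
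\begin{equation}\label{segment}
L_\rho|r|+T|\tilde r|=O(\rho^{-\kappa}),\qquad\pm\imag a\ge\eta/2,\qquad T|\imag b|\le L_\rho\eta/5 .
\end{equation}
Let $d\Theta=a\,dx+b\,dt$ with $\Theta(0,0)=0$, and put
\[
\nu(x,t)=e^{-i\Theta}G^{-1}\Phi\,G(0,0)\begin{pmatrix}\mu_\rho\\1\end{pmatrix}.
\]
By \eqref{conj},
\[
d\nu=\big(\diag(-2i\,d\Theta,0)+r\,dx+\tilde r\,dt\big)\nu .
\]
At time $0$ we have $\nu_1/\nu_2=m_\rho$ and $\partial_x\log\nu_2=r_{21}m_\rho+r_{22}$. So $\nu(\pm L_\rho,0)=(0,1+o(1))^{\mathsf T}$.

Now follow the segment from $(\pm L_\rho,0)$ to $(0,t)$, parametrized by $s\in[0,1]$. By \eqref{segment},
\[
\frac{d}{ds}\imag\Theta=\mp L_\rho\imag a+t\imag b\le-\tfrac3{10}L_\rho\eta .
\]
So $\nu_1/\nu_2$ solves a Riccati equation with zero initial value and damping at least $\frac35L_\rho\eta$, whose other coefficients are $O(\rho^{-\kappa})$. It follows that
\[
\nu(0,t)=\big(O(\epsilon),\,1+o(1)\big)^{\mathsf T},\qquad\epsilon=\rho^{-\kappa}(1+L_\rho\eta)^{-1}.
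\]

Evaluate $G$, $\Phi$ and $\Theta$ at $(0,t)$ from now on. The matrix $Y=G^{-1}\Phi\,G(0,0)P_\rho e^{i\Theta\sig}$ belongs to $\calG$, and its second column is $(1+o(1))\nu(0,t)$. So its diagonal entries are $1+o(1)$ and its off-diagonal entries are $O(\epsilon)$. We have
\[
N=G\,Y\,\big[e^{-i\Theta\sig}P_\rho^{-1}Pe^{i\Theta\sig}\big]\,e^{i(\theta-\Theta)\sig}.
\]
The bracket is $I+O(\epsilon)$, by \eqref{W.point} and $|\imag\Theta|\le L_\rho\eta/5$. The difference $\Theta-\theta=\sum_{n<k}\lam^{-n}\int_0^t\beta_n(0,s)\,ds$ is bounded, and it tends to $0$ if $p=1$. The first two assertions follow, on $\Sigma$ by continuity. On $\gamma$ we have $\epsilon=O(\rho^{-\kappa-2p})$, which gives \eqref{recon}.
\end{proof}

\section{Decomposition into a Small-Norm $\dbar$-Problem and a Riemann-Hilbert Problem on a Circle}\label{sec:decomp}

We factor $N=ME$, where $E$ carries the $\dbar$-derivative and $M$ is analytic.

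\subsection{The small-norm problem}

\begin{DBAR}\label{dbar.E}
Find a continuous matrix function $E$ on $\C$ such that $\dbar E=EW$ and $E\to I$ at infinity.
\end{DBAR}

\begin{lemma}\label{lem:E}
$\dbar$-Problem \ref{dbar.E} has a solution $E\in\calG$ with $|E|\le2$. If $n$ is allowed, then along $\gamma$
\[
E=I+\sum_{l=1}^nE_lz^{-l}+o(|z|^{-n}),\qquad E_l=\frac1\pi\int w^{l-1}EW\,d^2w=O(R^l).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:W}(i), the Neumann series for
\[
E(z)=I+\frac1\pi\int\frac{E(w)W(w)}{z-w}\,d^2w
\]
converges uniformly to a solution with $|E|\le2$. It lies in $W^{1,q}_{\loc}$ for all $q<\infty$. Since $W$ is traceless and $W^\#=-W$, the functions $\det E$ and $EE^\#$ are entire. So $E\in\calG$ by Liouville's theorem.

The remainder in the expansion is at most $|z|^{-n}\int|w|^n|W||z-w|^{-1}d^2w$. In a small sector around $\gamma$, $W$ decays exponentially by \eqref{W.point}. Outside this sector, $|z-w|\gtrsim|z|+|w|$. So the integral tends to $0$, by Lemma \ref{lem:W}(ii) and dominated convergence.
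\end{proof}

The function $J=\Psi E^{-1}\in\calG$ is analytic for $|z|>R$. By \eqref{Psi},
\begin{equation}\label{J.bound}
\log|J(z)|\lesssim T|z|^{2p}.
\end{equation}

\subsection{The problem on the circle}

By Lemma \ref{lem:infinity}, the pair $\Phi=\Phi(0,t,\cdot)$, $M=NE^{-1}$ solves the following problem.

\begin{RHP}\label{rhp}
Given $J\in\calG$, analytic for $|z|>R$, find $\Phi,M\in\calG$ with the following properties:
\begin{enumerate}
\item[(i)] $\Phi$ is entire, and $M$ is analytic for $R<|z|\le\infty$;
\item[(ii)] $M=\Phi J$ for $|z|>R$;
\item[(iii)] $M(\infty)=I$ if $p=1$, and $\Phi(0)=I$ if $p=2$.
\end{enumerate}
\end{RHP}

The next proposition requires no smallness of $J$.

\begin{proposition}\label{prop:max}
Riemann-Hilbert Problem \ref{rhp} has at most one solution. If $\log|J|\le K$ for $R<|z|<6R$, then a solution satisfies
\[
\log|M(z)|\le\frac{CKR}{|z|},\qquad|z|\ge2R,
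\]
with an absolute constant $C$.
\end{proposition}

\begin{proof}
For two solutions, $\tilde\Phi\Phi^{-1}=\tilde MM^{-1}$ is entire and bounded, so it equals $I$ by (iii).

The functions $\log|\Phi|$, $\log|M|$ and $\log|J|$ are nonnegative, subharmonic and locally Lipschitz. They vanish on the real axis, where the matrices are unitary. Thus, for $F=\Phi,M,J$ and $s>R$, the quantity
\[
[F]_s=\sup_{0<\vartheta<\pi}\frac{\log|F(se^{i\vartheta})|}{\sin\vartheta}
\]
is finite.

Compare $\log|\Phi|$ with a multiple of $\imag z$ in an upper half-disk. Compare $\log|M|$ with a multiple of $-\imag(1/z)$ in the part of the upper half-plane outside a disk. The maximum principle gives
\[
[\Phi]_{2R}\le\tfrac12[\Phi]_{4R},\qquad[M]_s\le\frac{2R}{s}[M]_{2R}\quad(s\ge2R).
\]
In the upper half of the annulus $R<|z|<6R$, the harmonic measure of the two arcs is $O(\sin\vartheta)$ on $|z|=2R$ and on $|z|=4R$. Hence $[J]_{2R}+[J]_{4R}\le CK$. Finally, $M=\Phi J$ and $|J^{-1}|=|J|$ give $\big|[M]_s-[\Phi]_s\big|\le[J]_s$. Therefore
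\[
[M]_{2R}\le\tfrac12[\Phi]_{4R}+[J]_{2R}\le\tfrac12[M]_{4R}+CK\le\tfrac14[M]_{2R}+CK .
\]
So $[M]_{2R}\le\frac43CK$. This proves the estimate in the upper half-plane, and $|M(\bar z)|=|M(z)|$.
\end{proof}

\subsection{Reconstruction of the potential}

\begin{proposition}\label{prop:apriori}
Suppose that $1+pj$ is allowed.
\begin{enumerate}
\item[(i)] Every regular solution satisfies $|\partial_x^ju(0,t)|\lesssim(TR^{2p+1})^{1+pj}$ for $t\in I$.
\item[(ii)] Let $u^n$ be regular solutions on $I$, with the same $A$, whose initial values converge locally uniformly. If $t_n\in I$ converges, then $\partial_x^ju^n(0,t_n)$ converges.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $R_1=TR^{2p+1}$. By \eqref{J.bound} and Proposition \ref{prop:max}, $|M|\lesssim1$ for $|z|\ge2R_1$. So $M=\sum_{l\ge0}M_lz^{-l}$ with $|M_l|\lesssim(2R_1)^l$. We have $1+pj\le\kappa<pk$, and $G\sig G^{-1}$ agrees with $\calR$ through order $z^{-pk}$. Hence, by \eqref{recon}, the coefficients $\calR_l(0,t)$ with $l\le1+pj$ are those of the expansion of
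\begin{equation}\label{R.ME}
ME\,\sig\,E^{-1}M^{-1}
\end{equation}
along $\gamma$. The inverses here are adjugates. So Lemma \ref{lem:E} gives $|\calR_l(0,t)|\lesssim R_1^l$, and (i) follows from Lemma \ref{lem:formal}(iii).

For (ii), the data converge in $C^{k-1}_{\loc}$ and weakly in $H^k_{\loc}$, by \eqref{H}. For fixed $z$, therefore, $G^n$ and $a^n$ converge locally uniformly in $x$ at time $0$, and $r^n$ converges weakly in $L^2_{\loc}$. The functions $m^n_\rho(\cdot,z)$ are bounded in $H^1$, and any uniform limit solves the limiting equation \eqref{Volterra}. So they converge. Thus $\Psi^n$ and $W^n$ converge pointwise. By Lemma \ref{lem:W} and dominated convergence in the Neumann series, $E^n$ converges pointwise and the allowed moments $E^n_l$ converge. By \eqref{J.bound}, $J^n$ converges locally uniformly to some $J$.

By Proposition \ref{prop:max}, the $M^n$ are uniformly bounded for $|z|\ge2R$. So the entire functions $\Phi^n=M^n(J^n)^{-1}$ are uniformly bounded on each large circle. By Montel's theorem, every subsequence of $(\Phi^n,M^n)$ has a further subsequence converging to a solution of Riemann-Hilbert Problem \ref{rhp} for $J$. That solution is unique, so each $M^n_l$ converges. Now use \eqref{R.ME} and Lemma \ref{lem:formal}(iii).
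\end{proof}

\section{Global Solutions of DNLS and NLS}\label{sec:global}

We use the classical local theory in the following form; see \cite{TF80} for \eqref{DNLS}. A datum in $H^\infty(\R)$ has a unique maximal solution that is continuous in time with values in $H^\infty(\R)$. By the usual energy estimates, this solution continues as long as its $W^{1,\infty}$ norm stays bounded.

\subsection{Bounded data}

\begin{lemma}\label{lem:unique}
Let $u,v\in L^\infty_tW^{1,\infty}_x$ be solutions on a compact time interval containing $0$. If $u_0-v_0\in L^2$, then $\|u(\cdot,t)-v(\cdot,t)\|_{L^2}\le e^{C|t|}\|u_0-v_0\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $w=u-v$, and identify $\C$ with $\R^2$. The map $u\mapsto|u|^2u$ is a gradient. So $|u|^2u-|v|^2v=Hw$, where $H$ is a real symmetric matrix with $H$ and $H_x$ bounded. Let $\phi=\jb{x/\ell}^{-2}$ with $\ell\ge1$, so that $|\phi'|\le\phi/\ell$. For \eqref{DNLS},
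\[
\frac d{dt}\int\phi|w|^2=2\int\phi'\imag(\bar ww_x)+\int\big(\phi'\,w\cdot Hw-\phi\,w\cdot H_xw\big).
\]
The computation is valid because $\phi^{1/2}w\in L^\infty_tH^1_x\cap W^{1,\infty}_tH^{-1}_x$. The right side is bounded in modulus by
\[
C\int\phi|w|^2+\ell^{-2}\int\phi|w_x|^2\le C\int\phi|w|^2+C/\ell .
\]
The same bound holds for \eqref{NLS}. Apply Gronwall's inequality and let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\sigma=0$. Then $\kappa=1+p(k-2)\ge k-1$, and $1+pj$ is allowed for $j\le k-2$. Every translate of $u_0$ satisfies \eqref{H} with $A=C_k(1+\|u_0\|_{H^k_{\ul}})$, for every $T\ge1$.

Suppose first that $u_0\in H^\infty$. The translates of its solution are regular on compact subintervals of the lifespan. By \eqref{R},
\[
TR^{2p+1}\le C_kA^{C_k}\,T^{1+10/(k-1)} .
\]
So Proposition \ref{prop:apriori}(i), with $T=\jb{t}$, gives the estimate in (i). The case $k=3$ shows that these solutions are global.

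Now let $u_0\in H^k_{\ul}$. By cutting off and mollifying, choose $u_0^n\in H^\infty$ converging locally uniformly to $u_0$, with $\|u_0^n\|_{H^k_{\ul}}\le C_k\|u_0\|_{H^k_{\ul}}$. Apply Proposition \ref{prop:apriori}(ii) to the translates $u^n(\cdot+x_n,\cdot)$. It shows that $\partial_x^ju^n(x_n,t_n)$ converges whenever $(x_n,t_n)$ does. This holds for every sequence of $H^\infty$ data that is bounded in $H^k_{\ul}$ and converges locally uniformly to $u_0$. Interlacing such sequences shows that $\partial_x^ju^n$ converges locally uniformly, and that the limit does not depend on the sequence.

Define $\calM u_0=\lim u^n$. It solves the equation and satisfies (i). For a general sequence as in (ii), choose $w_0^n\in H^\infty$, bounded in $H^k_{\ul}$, such that $\partial_x^j\calM w_0^n$ is within $1/n$ of $\partial_x^j\calM u_0^n$ on $[-n,n]^2$ for $j\le k-2$. Then $w_0^n\to u_0$ locally uniformly, and (ii) follows. Part (iii) follows from (i) and Lemma \ref{lem:unique}.
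\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (i) follows from Theorem \ref{thm:main} with $k$ large, and (iii) from Lemma \ref{lem:unique}.

For (ii), a closed ball of $H^2_{\ul}$ is compact for locally uniform convergence. So $u_0\mapsto(\calM u_0)(0,t)$ is uniformly continuous on it. Since $\calM$ commutes with translations, for each $\eps>0$ there is $\delta>0$ such that $\|u_0(\cdot+y)-u_0\|_{L^\infty}<\delta$ implies $\|u(\cdot+y,t)-u(\cdot,t)\|_{L^\infty}\le\eps$. This gives almost periodicity and the inclusion of modules.
\end{proof}

\subsection{Growing data}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
Let $\psi\in C_c^\infty$ equal $1$ near $0$, and let $u^n$ be the solution with datum $\psi(x/n)u_0(x)$. These data are bounded in $\calB^\sigma$. Given $j$, choose $k$ so large that
\[
\kappa>1+pj,\qquad\kappa\ge\tfrac23(1-\sigma)(1+pk).
\]
For $|x|\le L_\rho$ and $\rho\ge1$ we have $\jb{x_0+x}\le CT\jb{x_0}\rho^p$. So the data translated by $x_0$ satisfy \eqref{H} with $A=C\jb{x_0}^{\sigma/p}$, where $C$ is independent of $n$ and $x_0$. For fixed $T$,
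\[
TR^{2p+1}\le CA^{15/(1-\sigma)}\le C\jb{x_0}^{\sigma'/p}.
\]
As in the preceding subsection, Proposition \ref{prop:apriori} shows that $\partial_x^ju^n$ converges locally uniformly, and that its limit is $O(\jb{x}^{\sigma'(j+1/p)})$ for $|t|\le T$. This proves (i).

Let $v$ be a solution as in (ii). We may assume $\tau\ge\sigma$. Apply Proposition \ref{prop:apriori}(ii), with $\tau$ in place of $\sigma$, to any fixed translate of the sequence $u^1,v,u^2,v,\dots$. It gives $v=u$.

It remains to exhibit blow-up in $\calB^1$. For \eqref{NLS}, take
\[
u=(1-t)^{-1/2}\exp\Big(-\frac{ix^2}{4(1-t)}-2i\log(1-t)\Big).
\]
For \eqref{DNLS} we use the familiar self-similar reduction. With $y=x/\sqrt{1-t}$ and $f$ real, the function
\[
u=(1-t)^{-1/4}f(y)\exp\Big(-\frac{iy^2}8-\frac{3i}4\int_0^yf^2\Big)
\]
is a solution provided that $f''+\frac1{16}f(y+f^2)(y+3f^2)=0$. Take $f(0)=1$ and $f'(0)=0$. The quantity $\mathcal E=f'^2+\frac1{16}f^2(y+f^2)^2$ satisfies
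\[
|\mathcal E'|=\tfrac18f^2|y+f^2|\le\tfrac12|f|\mathcal E^{1/2},\qquad|f|\lesssim|y|^{1/2}+\mathcal E^{1/6}.
\]
So $F=\mathcal E+\jb{y}^3$ obeys $|F'|\lesssim F^{2/3}$. Hence $f$ is global, $|f|\lesssim\jb{y}^{1/2}$ and $|f'|\lesssim\jb{y}^{3/2}$. The equation for $f$ then gives $|f^{(j)}|\le C_j\jb{y}^{j+1/2}$. Thus $u(\cdot,t)\in\calB^1$ for $t<1$, while $u(0,t)=(1-t)^{-1/4}$.
\end{proof}

\section{Large-Time Growth of Solutions}\label{sec:growth}

We use the notation $Z$, $\phi_\zeta$, $B$, $D$ of Appendix \ref{app:Darboux}. For a partition $Z=Z_1\cup Z_2$, put
\[
d=\diag(d_1,d_2),\qquad d_i=\prod_{\zeta\in Z_i}\phi_\zeta .
\]
Then $Bd^{-1}\in\calG$. The choice of partition corresponds to the renormalization of residue conditions in \cite[Appendix B]{JLPS18}.

\subsection{Nearly linear growth}

\begin{proposition}\label{prop:collision}
For each large $n$ there is a solution $u_n$ such that
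\[
|u_n(0,T_n)|\ge n,\qquad T_n=2n\log3n,
\]
and the initial values $u_n(\cdot,0)$ form a bounded subset of $C_b^\infty$.
\end{proposition}

\begin{proof}
For $1\le j\le n$, let $\lam_j=i+j/n$, and let $z_j$ be the root of $z^p=\lam_j$ in the first quadrant. Apply Lemma \ref{lem:Darboux} to the zero solution, with
\[
v_j=(e^{-i\theta_j},e^{i\theta_j})^{\mathsf T},\qquad\theta_j=\lam_jx+2\lam_j^2(t-T_n),
\]
and call the result $u_n$. Since $2p\imag z_j\ge1$, we have $|u_n(0,T_n)|\ge n$.

Now let $t=0$ and fix $x$. Constants below are independent of $x$ and $n$. Put $\ell=\log3n$ and $f_l=(\lam-\lam_l)/(\lam-\bar\lam_l)$. For $j\ne l$, the number $w_{|j-l|}=-\log|f_l(\lam_j)|$ depends only on $|j-l|$ and lies in $[0,\ell]$. Also $\log|e^{2i\theta_j}|=16\ell j-2x$. Set
\[
g_j=16\ell j-2x+\sum_{l<j}w_{j-l}-\sum_{l>j}w_{l-j}.
\]
Then $g_{j+1}-g_j=16\ell+w_j+w_{n-j}\ge16\ell$. Choose $j_0$ minimizing $|g_j|$. For $j\ne j_0$, the number $g_j$ has the sign of $j-j_0$, and $|g_j|\ge8\ell|j-j_0|$.

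Put $z_j$ in $Z_1$ for $j\le j_0$, and in $Z_2$ for $j>j_0$. If $p=2$, put $-\bar z_j$ in the other class. Then $d_1/d_2=\prod_{l\le j_0}f_l\big/\prod_{l>j_0}f_l$. The rational function $H=Bd^{-1}\in\calG$ equals $I$ at infinity and has at most simple poles, on $Z\cup\bar Z$. Let $H_1,H_2$ be its columns. The condition $B(z_j)v_j=0$ becomes
\begin{align*}
\Res_{z_j}H_1&=-e^{2i\theta_j}\Res_{z_j}(d_2/d_1)\,H_2(z_j),&&j\le j_0,\\
\Res_{z_j}H_2&=-e^{-2i\theta_j}\Res_{z_j}(d_1/d_2)\,H_1(z_j),&&j>j_0,
\end{align*}
where the column on the right is regular at $z_j$. The scalar coefficients have moduli comparable to $e^{\tilde g_j}$ and $e^{-\tilde g_j}$ respectively, where
\[
\tilde g_j=16\ell j-2x+\sum_{l\le j_0,\ l\ne j}w_{|j-l|}-\sum_{l>j_0,\ l\ne j}w_{|j-l|}.
\]
Since $|\tilde g_j-g_j|\le2\ell|j-j_0|$, these coefficients are $O(n^{-6})$ for $j\ne j_0$. By symmetry, the residues at the $2p$ poles belonging to one index have the same norm.

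Let $Y$ be that norm for $j_0$, and let $y$ be its maximum over the other indices. The poles are at least $c/n$ apart, and $H$ is $I$ plus its principal parts. Hence $y\lesssim n^{-6}(1+nY+n^2y)$.

All poles lie in $|z|\le\sqrt2$, at distance at least $c$ from $\R$, and those belonging to $j_0$ are at least $c$ apart. Since $|H|=1$ on $\R$, it follows that $Y\lesssim1+ny$.

For large $n$, these two inequalities give $Y\lesssim1$ and $y\lesssim n^{-5}$. So $|H|\lesssim1$ for $|z|\ge2$. By Lemma \ref{lem:Darboux}, the series $\calR$ of $u_n$ is $DH\sig H^{-1}D^{-1}$. Each of its coefficients is therefore bounded independently of $x$ and $n$, and Lemma \ref{lem:formal}(iii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(i)]
Let $\psi_n$ be cutoffs equal to $1$ on $[-l_n,l_n]$ and supported in $[-l_n-1,l_n+1]$, with uniformly bounded derivatives. Let $u_0$ be a sum of translates of the functions $\psi_nu_n(\cdot,0)$ with disjoint supports. Then $u_0\in C_b^\infty$, and $u_0$ lies in a ball of $H^2_{\ul}$ that does not depend on the $l_n$.

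By Theorem \ref{thm:main}(ii), we can choose $l_n$ so that every datum in this ball that agrees with $u_n(\cdot,0)$ on $[-l_n,l_n]$ has a solution of modulus at least $n/2$ at $(0,T_n)$. Then $\|u(\cdot,T_n)\|_{L^\infty}\ge n/2\ge cT_n/\log T_n$.
\end{proof}

\subsection{Limit-periodic data}

We next hide many small, fast solitons in a given solution.

\begin{proposition}\label{prop:insert}
Let $u$ be a solution that is bounded in $C_b^\infty$ for $t\ge0$. Let $K,\eps>0$ and $m\in\mathbb N$. There is $\tilde u_0\in C_b^\infty$ with $\|\tilde u_0-u_0\|_{C^m}<\eps$ whose solution satisfies $|\tilde u(0,T)|\ge2K-|u(0,T)|$ for some $T>0$.
\end{proposition}

\begin{proof}
Constants may depend on $u$, $K$ and $m$. For a large integer $X$, put
\[
n=X^{pm+2},\qquad T=n^3,\qquad z_j=X+\frac{j+iK}n,\qquad\lam_j=z_j^p\qquad(1\le j\le n).
\]
Apply Lemma \ref{lem:Darboux} with $v_j(0,T)=(1,1)^{\mathsf T}$. The lower bound on $|\tilde u(0,T)|$ follows at once. We show that $\|\tilde u_0-u_0\|_{C^m}\lesssim1/X$.

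\emph{Step 1: at most one soliton is near a given point.}
Fix $k>m$, independent of $X$, so large that $|r|+|\tilde r|\lesssim n^{-6}$ at each $z_j$ for $t\ge0$. Since $\imag\lam_j\gtrsim1/n$, equation \eqref{Volterra} with upper limit $\infty$ has a solution of size $O(n^{-5})$ on the whole line. At each time it describes the line of solutions of $\psi_x=U\psi$ that decay at $+\infty$. The same construction works at $-\infty$. Since $V$ is bounded, the time evolution preserves these two lines.

Let $d\Theta=a\,dx+b\,dt$ with $\Theta(0,T)=0$. By \eqref{conj}, we obtain solutions $\psi^\pm$ of \eqref{LS} at $z_j$ such that, for $0\le t\le T$,
\[
G^{-1}\psi^+=e^{i\Theta+\epsilon_+}\begin{pmatrix}O(n^{-5})\\1\end{pmatrix},\qquad
G^{-1}\psi^-=e^{-i\Theta+\epsilon_-}\begin{pmatrix}1\\O(n^{-5})\end{pmatrix},
\]
with $\epsilon_\pm=O(n^{-6}(|x|+T))$. Since $G(z_j)=I+O(1/X)$, we have $v_j=c_+\psi^++c_-\psi^-$ with $c_\pm=1+o(1)$.

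Now let $t=0$ and fix $x$. There are real numbers $\Theta_s=O(|x|+T)$, independent of $j$, such that
\[
h_j:=\frac{\imag\Theta(z_j)}{\imag\lam_j}=x-4T\real\lam_j+\sum_{s=1}^{k-1}\Theta_s\frac{\imag\lam_j^{-s}}{\imag\lam_j}.
\]
The last quotient is a homogeneous polynomial of degree $s+1$ in $1/\lam_j$ and $1/\bar\lam_j$. If $|x|\ge10TX^p$, then $|h_j|\ge|x|/2$ for every $j$. Otherwise, for $j\ne l$,
\[
|h_j-h_l|\ge4T|\real(\lam_j-\lam_l)|-CTX^{-2p}|\lam_j-\lam_l|\gtrsim n^2 .
\]
In both cases, for all $j$ with at most one exception, $|\imag\Theta(z_j)|\gtrsim n$, and this quantity is much larger than $|\epsilon_\pm|$. So $G^{-1}v_j$ is proportional to $(1,c_j)^{\mathsf T}$ or to $(c_j,1)^{\mathsf T}$, where $|c_j|\le1$ and $\sum_j|c_j|\lesssim1$. Put $z_j$ in $Z_1$ in the first case and in $Z_2$ in the second. If $p=2$, put $-\bar z_j$ in the other class. The same description then holds at that point, because $G(-\bar z)=\sigma_1\overline{G(z)}\sigma_1$.

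\emph{Step 2: comparison of the potentials.}
The function $H=BGd^{-1}G^{-1}\in\calG$ is meromorphic for $0<|z|\le\infty$, with at most simple poles, on $Z\cup\bar Z$. For $\zeta\in Z_i$,
\[
|d_i'(\zeta)|\gtrsim n\prod_{l\ge1}(1+4K^2/l^2)^{-1}\gtrsim n .
\]
If $\zeta$ belongs to the index $j$, then $B(\zeta)v_\zeta=0$ and $|B(\zeta)|\le1$ show that the $i$th column of $BG$ is $O(|c_j|)$ at $\zeta$. So the residues of $H$ at $\zeta$ and $\bar\zeta$ are $O(|c_j|/n)$.

Let $\Pi$ be the sum of the principal parts of $H$. Its coefficient of $z^{-s}$ at infinity is $O(X^{s-1}/n)$, which is $O(1/X)$ for $s\le1+pm$. For $|z|\le1$, each factor of $B$ and of $d$ is $I+O(1/(nX))$. So $B$, $d$ and $D$ are $I+O(1/X)$ there. Consequently $H-\Pi-I$ is analytic for $1\le|z|\le\infty$ and is $O(1/X)$ on $|z|=1$. Thus the coefficients of $DH-I$ at infinity, through order $z^{-1-pm}$, are $O(1/X)$.

Finally, $Gd^{-1}G^{-1}$ commutes with $G\sig G^{-1}=\calR+O(z^{-1-pk})$. By Lemma \ref{lem:Darboux},
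\[
\tilde\calR=DH\,\calR\,(DH)^{-1}+O(z^{-1-pk}).
\]
So $\tilde\calR_s-\calR_s=O(1/X)$ for $s\le1+pm$, uniformly in $x$. Now apply Lemma \ref{lem:formal}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(ii)]
For $K\in\mathbb N$, let $\mathcal O_K$ be the set of data in $\mathcal P$ with $\sup_{t\ge0}\|u(\cdot,t)\|_{L^\infty}>K$. It is open by Theorem \ref{thm:main}(ii). Solutions are bounded on compact time intervals. So, by Baire's theorem, it suffices to approximate each $u_0\notin\mathcal O_K$ having an integer period by elements of $\mathcal O_K$.

For such a datum, $u$ is smooth and periodic, and $|u|\le K$ for $t\ge0$. For each $j\ge1$, the classical conservation laws \cite{KN78,ZS72} include one of the form $\|\partial_x^ju\|_{L^2}^2$ plus integrals of monomials containing fewer than $2j$ derivatives. Norms and integrals are taken over a period. By integration by parts and the Gagliardo--Nirenberg inequality, the additional terms are $O(1+\|u\|_{H^j}^{2-1/j})$. So $u$ is bounded in $C_b^\infty$ for $t\ge0$.

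Given $m\ge2$ and $\eps>0$, apply Proposition \ref{prop:insert} with $2K$ in place of $K$. It gives $\tilde u_0$ with $\|\tilde u_0-u_0\|_{C^m}<\eps$ and $|\tilde u(0,T)|\ge3K$. Let $\psi\in C_c^\infty(-1/2,1/2)$ equal $1$ near $0$. For $l\in\mathbb N$, let $w_l$ be the $l$-periodic extension of $\psi(x/l)(\tilde u_0-u_0)$. Then $u_0+w_l\in\mathcal P$ and $\|w_l\|_{C^m}\le C_m\eps$, and $u_0+w_l\to\tilde u_0$ locally uniformly as $l\to\infty$. By Theorem \ref{thm:main}(ii), $u_0+w_l\in\mathcal O_K$ for large $l$.
\end{proof}

\appendix

\section{The Darboux Transformation}\label{app:Darboux}

We recall the classical dressing construction in the form used above; compare \cite{TU00}. Let $u$ be a smooth solution, and let $z_1,\dots,z_n$ be distinct points of the open first quadrant. Let $v_j=v_{z_j}$ be nonzero vector solutions of \eqref{LS} at $z=z_j$. If $p=1$, let $Z=\{z_j\}$. If $p=2$, let $Z=\{z_j\}\cup\{-\bar z_j\}$ and
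\[
v_{-\bar z_j}=\sigma_1\bar v_j,\qquad\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
This vector solves \eqref{LS} at $-\bar z_j$. Put $\phi_\zeta(z)=(z-\zeta)/(z-\bar\zeta)$ and
\[
B(x,t,z)=\prod_{\zeta\in Z}\big(I+(\phi_\zeta(z)-1)\Pi_\zeta(x,t)\big).
\]
The rank-one orthogonal projections $\Pi_\zeta$ are chosen successively, from the right, so that $B(\zeta)v_\zeta=0$ for every $\zeta\in Z$. They are smooth in $(x,t)$.

The matrix $B$ is analytic with $|B|\le1$ in the upper half-plane. It satisfies $B^\#=B^{-1}$, $B(\infty)=I$ and $\det B=\prod\phi_\zeta$. By Liouville's theorem, these properties and the conditions $B(\zeta)v_\zeta=0$ determine $B$. If $p=2$, it follows that $\sigma_1\overline{B(-\bar z)}\sigma_1=B(z)$, or equivalently
\begin{equation}\label{B.sym}
\sig B(-z)\sig=B(z)/\det B(z).
\end{equation}
In this case $\det B(0)=1$, so $B(0)$ is diagonal and unitary. Let $D=B(0)^{-1}$ if $p=2$, and $D=I$ if $p=1$.

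\begin{lemma}\label{lem:Darboux}
There is a smooth solution $\tilde u$ whose series from Lemma \ref{lem:formal}(iii) is
\[
\tilde\calR=DB\,\calR\,(DB)^{-1}.
\]
If $u$ is bounded in $C_b^\infty$ on a time interval, then so is $\tilde u$. At a point where all $v_j$ equal $(1,1)^{\mathsf T}$,
\[
|\tilde u|\ge2p\sum_j\imag z_j-|u| .
\]
\end{lemma}

\begin{proof}
Let $F=DB$ and $\tilde\Phi=F\,\Phi\,F(0,0,\cdot)^{-1}\in\calG$. The residue of $F(0,0,\cdot)^{-1}$ at $\zeta\in Z$ has range spanned by $v_\zeta(0,0)$, and $F\Phi$ annihilates this vector at $\zeta$. So $\tilde\Phi$ is regular on $Z$, and by symmetry it is entire.

Hence $\tilde U=F_xF^{-1}+FUF^{-1}$ and $\tilde V=F_tF^{-1}+FVF^{-1}$ are polynomials in $z$ with coefficients in $\mathfrak{su}(2)$, and they have zero curvature. If $p=2$, they vanish at $z=0$, and by \eqref{B.sym} they have the same parity as $U$ and $V$. Expanding at infinity, we see that $\tilde U$ has the form \eqref{Lax} for a smooth function $\tilde u$.

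The formal series $Fe^S$ diagonalizes $\partial_x-\tilde U$. It factors as the exponential of an off-diagonal series times a diagonal series. By uniqueness in Lemma \ref{lem:formal}, the first factor is $e^{\tilde S}$. This gives the formula for $\tilde\calR$.

By Lemma \ref{lem:formal}(ii), $V=-2i\lam^2\calR+O(z^{p-2})$ for any potential. Hence $\tilde V=-2i\lam^2\tilde\calR+O(z^{p-2})$. Together with $\tilde V(0)=0$ when $p=2$, this identifies $\tilde V$ with the matrix \eqref{Lax} of $\tilde u$. So $\tilde u$ is a solution.

The coefficients of $B^{\pm1}$ at infinity are bounded uniformly in $(x,t)$, which gives the assertion about $C_b^\infty$. If all $v_\zeta$ equal $(1,1)^{\mathsf T}$, then every $\Pi_\zeta$ equals $\frac12(I+\sigma_1)$. The $(1,2)$ entry of $B$ is then $-iz^{-1}\sum_{\zeta\in Z}\imag\zeta+O(z^{-2})$, and the last assertion follows from $|\tilde u|=|(\tilde\calR_1)_{12}|$.
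\end{proof}

By Theorem \ref{thm:main}(iii), the solutions obtained from this lemma in Section \ref{sec:growth} coincide with those given by $\calM$.

\end{document}
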